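\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Sharp phase transition and mass gap for the sinh-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sinh-Gordon model on $\R^2$ with an external squared mass $-\beta$ of either sign, in the whole subcritical range $b^2<1$. We prove that it has a critical point $\beta_c\in(0,\infty)$ and a mass gap at every $\beta\neq\beta_c$. Below $\beta_c$ the log-Sobolev inequality holds uniformly in the regularisations. Above $\beta_c$ the symmetry is spontaneously broken and the plus and minus phases are massive.

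Random currents and the Lee--Yang theorem are not available for this model. The proof starts instead from the Ding--Song--Sun inequality, which yields a mean-field bound for arbitrary domains and a Harnack inequality for a duplicated system.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two results in this paper. The main one (Section~\ref{sec:main} and the appendices) describes the sinh-Gordon model, with an arbitrary real mass term, everywhere except at one critical point. The other (Section~\ref{sec:MF}) is a correlation inequality for the Griffiths--Hurst--Sherman (GHS) class: freezing the spins outside any domain at their mean values increases the magnetisation inside. It can be read on its own, and Section~\ref{sec:main} uses it throughout.

Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} recently constructed the sinh-Gordon model without mass term for $b^2<1/2$ and proved a log-Sobolev inequality and a mass gap; see \cite{ABHZ} for the hierarchical model with $b^2<1$. The action of that model is convex. Their extension \cite{ABBD2} of the Ding--Song--Sun (DSS) inequality \cite{DSS} does not need convexity, and they point out that it gives log-Sobolev inequalities for lattice models as long as the susceptibility is bounded. This raises two questions. Does the susceptibility remain bounded until the symmetry breaks? Is the theory massive again afterwards?

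Much is known on a fixed lattice. Sharpness of the transition was proved for the Ising and $\vp^4$ models in \cite{ABF}, see also \cite{DT}, and for general real spins in \cite{PV}. For the ordered phase, see \cite{Bod,Sev,DGR} for the Ising model and \cite{GPPS,GKPPS} for real spins. These arguments vary the nearest-neighbour coupling. A finite change of the mass of a continuum field corresponds to a change of that coupling of order $\eps^2$, where $\eps$ is the lattice spacing, so the resulting bounds are not uniform in $\eps$. For the continuum $\vp^4_2$ model, the classical results give a mass gap in nonzero field \cite{GRS}, in the single phase region \cite{MR}, and deep in the two-phase region \cite{GJS1,GJS2}.

We answer both questions for the continuum sinh-Gordon model. A $\cosh$ potential with an arbitrary quadratic term is not a limit of Ising models \cite{New}, so we use no Ising approximation. The main new estimate (Proposition~\ref{prop:contact}) bounds the effect of a change of mass from below, uniformly in $\eps$, by the number of places where two random clusters come close. It lets us carry out in the continuum the sharpness argument of Duminil-Copin and Tassion \cite{DT} and the surface tension argument of Lebowitz and Pfister \cite{LP}. The gap in the ordered phase then comes from a contraction along nested circuits.

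\section{Phase diagram of the sinh-Gordon model}\label{sec:main}

\subsection{The phase diagram and its consequences}

Let $1/\eps$ be an integer, let $D\subset\eps\Z^2$ be finite, and let $\partial D$ be the set of its outer neighbours. We write $\int_D$ for $\eps^2\sum_{x\in D}$ and $\vp(f)=\int f\vp$. For $b,\mu>0$ and $\beta\in\R$, the regularised measure with boundary condition $\eta:\partial D\to\R$ and external field $g:D\to\R$ is
\begin{equation}\label{e:nu}
\nu_D^{\eta,g}(d\vp)\propto\exp\Big[-\frac12\sum_{xy}(\vp_x-\vp_y)^2-\int_D\Big(\mu_\eps\cosh(\alpha\vp)-\frac\beta2\vp^2-g\vp\Big)\Big]d\vp ,
\end{equation}
where $\alpha=\sqrt{8\pi}\,b$ and $\mu_\eps=\mu\eps^{2b^2}$. The sum is over the edges meeting $D$, and $\vp=\eta$ on $\partial D$. For $\beta=0$ this is the model of \cite{ABBD}, up to the normalisation of $\vp$ and $\mu$.

Take $\eta=0$ and a constant field $h\geq0$. For $b^2<1$ and every $\beta$, the limits $\eps\to0$ and then $D\uparrow\R^2$ define a Euclidean invariant measure $\nu^h$, and $\nu^+=\lim_{h\downarrow0}\nu^h$ exists; see Appendix~\ref{app:limit}. Let $m(h)$ and $m^*=m^*(\beta)$ be the means of the field under $\nu^h$ and $\nu^+$.

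\begin{theorem}\label{thm:main}
Let $b^2\in(0,1)$ and $\mu>0$. There is $K(b)\in(0,\infty)$ such that, with $\beta_c=K(b)\mu^{1/(1+b^2)}$,
\begin{equation}
m^*(\beta)=0\quad(\beta<\beta_c),\qquad m^*(\beta)\geq c(\beta-\beta_c)\quad(\beta>\beta_c),
\end{equation}
where $c>0$ is locally uniform in $\beta$. For every $\beta\neq\beta_c$, the measure $\nu^+$ satisfies the Osterwalder--Schrader axioms and has a mass gap. In particular, there is $\gamma>0$ such that, for $f\in C_c^\infty(\R^2)$ and $f_x=f(\cdot-x)$,
\begin{equation}\label{e:decay}
\big|\avg{\vp(f);\vp(f_x)}_{\nu^+}\big|\leq C_fe^{-\gamma|x|}.
\end{equation}
\end{theorem}

\begin{corollary}
Let $b^2\in(0,1)$, and consider \eqref{e:nu} on a torus of side $L$ with $g=0$. If $\beta<\beta_c$, the log-Sobolev inequality for the $L^2$ gradient holds with a constant that is uniform in small $\eps$ and large $L$. If $\beta>\beta_c$, there is no such constant.
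\end{corollary}

\begin{proof}
Let $\chi_t$ be the susceptibility with $\beta$ replaced by $\beta-1/t$. By \cite[Section~2]{BD}, which applies to the GHS class by \cite{ABBD,ABBD2}, the inverse log-Sobolev constant is at most $\int_0^\infty e^{-2\lambda_t}dt$, where $\lambda_t=\int_0^t(s^{-1}-s^{-2}\chi_s)ds$. For small $t$, the Brascamp--Lieb inequality gives $\chi_t\leq t/(1-\beta t)$. For $\beta<\beta_c$ we have $\chi_t\leq C$, by Proposition~\ref{prop:sub} and the proof of the theorem below. Hence $e^{-2\lambda_t}\leq C(1+t)^{-2}$.

Conversely, a uniform log-Sobolev inequality bounds the susceptibility. The GHS and Griffiths inequalities then give $m(h)\leq Ch$, so $m^*=0$.
\end{proof}

Since $\beta_c>0$, the model without mass term lies strictly inside the symmetric phase. The mass gap and log-Sobolev inequality of \cite{ABBD} are thus included, for all $b^2<1$. We prove nothing at $\beta=\beta_c$. In particular, we do not show that the transition is continuous, although we expect it to be in the Ising universality class.

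\subsection{Proof of the phase diagram}\label{sec:proof}

Distances are in the sup norm and $\Lambda_r(x)=\{y:|y-x|<r\}$. A \emph{square} is a set $z+[0,1)^2$ with $z\in\Z^2$, and $B_0=[0,1)^2$. For a lattice function $w$ we set $w(B)=\int_Bw$ and
\begin{equation}
\partial_Dw=\sum_{y\in D,\ y'\notin D,\ y\sim y'}w(y).
\end{equation}
We write $m_D^{\eta,g}(x)$ for the mean of $\vp_x$ under \eqref{e:nu}, and $S_D$ for the two-point function when $\eta=g=0$. The lattice Laplacian is $\Delta$, and $\delta_x=\eps^{-2}1_x$. Constants may depend on $b,\mu$ and on upper bounds for $\beta$ and the fields, but not on $\eps$, which is always small.

We use the Griffiths, FKG, GHS and Brascamp--Lieb inequalities \cite{Simon,EMN,BL}, and Ginibre's inequality \cite{Gin}, by which replacing $(\eta,g)$ by $(|\eta|,|g|)$ increases the absolute values of all moments.

We also use the random cluster representation, for $\eta,g\geq0$. Given $\vp$, open each edge $xy$ with probability $1-e^{-2(\vp_x\vp_y)_+}$, and join each $x$ to a ghost vertex with probability $1-e^{-2\eps^2g_x(\vp_x)_+}$. The boundary is identified with the ghost. We call $|\vp|$ and the states of all these edges the \emph{cluster variables}. Given them, $\vp$ is positive on the cluster $\cG$ of the ghost and has independent uniform signs on the other clusters. Its conditional mean is therefore
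\begin{equation}
\vp^+=\vp1_{\cG}\geq0 .
\end{equation}
Given $|\vp|$ and the lattice edges, a cluster $\mathcal C$ is not joined to the ghost with probability at most $2\exp(-2\int_{\mathcal C}g|\vp|)$.

The cluster variables satisfy the FKG inequality. They increase stochastically with $D,\eta,g,\beta$, and decrease with $\mu$. Given those outside a set, their law inside dominates the one with $\eta=g=0$, and is dominated by the one with $\eta=|\vp|$. These standard facts, see for example \cite{GPPS}, hold because the signs form an Ising model given $|\vp|$, whose partition function is log-supermodular in $|\vp|$ and the couplings.

The two phases are characterised by finite-size conditions. Let $\eta_*=16^{-25}$.
\begin{description}
\item[(Sub)] There is $n$ such that, for all small $\eps$, some set $D$ of diameter at most $n$ and some $x\in D$ satisfy $\partial_DS_D(x,\cdot)\leq3/4$.
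\item[(Sup)] There is $L_1$ such that, for all small $\eps$ and some integer $L\leq L_1$, the annulus $\Lambda_{3L/2}\setminus\Lambda_L$ contains an open circuit around $\Lambda_L$ with $\nu^{0,0}_{\Lambda_{2L}}$-probability at least $1-\eta_*/2$.
\end{description}

\begin{proposition}\label{prop:sub}
Condition {\rm(Sub)} implies $m^*=0$, the decay \eqref{e:decay}, and a bound on the susceptibility of large tori that is uniform in small $\eps$. It holds for some $\beta>0$.
\end{proposition}

\begin{proposition}\label{prop:sharp}
If {\rm(Sub)} fails at $\beta_1\geq0$, then $m^*(\beta)\geq c(\beta-\beta_1)$ for $\beta>\beta_1$.
\end{proposition}

\begin{proposition}\label{prop:circuits}
If $m^*(\beta_1)>0$, then {\rm(Sup)} holds for every $\beta>\beta_1$. Moreover, {\rm(Sup)} holds for some pair $\beta,\mu>0$.
\end{proposition}

\begin{proposition}\label{prop:sup}
Condition {\rm(Sup)} implies $m^*>0$ and the decay \eqref{e:decay}.
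\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. Scale covariance gives $\beta_c=K(b)\mu^{1/(1+b^2)}$. Proposition~\ref{prop:sub} gives $K(b)>0$, and Propositions~\ref{prop:circuits} and~\ref{prop:sup} give $K(b)<\infty$.

By Proposition~\ref{prop:sharp}, (Sub) holds on $[0,\beta_c)$, and then for $\beta<0$ by monotonicity. It fails above $\beta_c$, which gives the lower bound on $m^*$. By Proposition~\ref{prop:circuits}, (Sup) holds above $\beta_c$. Hence \eqref{e:decay} holds for all $\beta\neq\beta_c$. The axioms and the mass gap follow as explained in Appendix~\ref{app:limit}.
\end{proof}

We first prove a priori bounds (Section~\ref{sec:apriori}) and the contact estimate (Section~\ref{sec:contact}). The four propositions are proved in Sections~\ref{sec:sharp}--\ref{sec:contraction}. From now on $\beta\geq0$. For $\beta<0$ we need only upper bounds on moments, which follow by monotonicity, and the first assertion of Proposition~\ref{prop:sub}, whose proof does not use the sign of $\beta$.

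\subsection{Coming down from infinity}\label{sec:apriori}

Section~\ref{sec:MF} provides two inequalities. For nonnegative fields and boundary conditions, any $k$ of arbitrary sign, and $x\in D'\subset D$,
\begin{gather}
m_D^{\eta,g+k}(x)+m_D^{\eta,g-k}(x)\leq2m_D^{\eta,g}(x),\label{e:DSS}\\
m_D^{\eta,g}(x)\leq m_{D'}^{\eta',g}(x)\qquad\text{if }\eta'\geq m_D^{\eta,g}\text{ on }\partial D'.\label{e:MF}
\end{gather}

\begin{lemma}\label{lem:SD}
Let $\eta,g\geq0$ and $q(x)=\alpha^2\mu_\eps\avg{\cosh\alpha\vp_x}$. Then $m=m_D^{\eta,g}$ satisfies
\begin{equation}\label{e:SD}
(-\Delta-\beta)m\leq g\leq(-\Delta+q)m\qquad\text{on }D.
\end{equation}
If $\eta=g=0$ and $f\geq0$, then $S_D(f,\cdot)$ satisfies both inequalities with $f$ in place of $g$. In general, $\avg{\vp_z;\vp_\cdot}$ satisfies the first one with $\delta_z$ in place of $g$. Here $\alpha$ may be any positive number and $\mu_\eps$ any positive function of $x$.
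\end{lemma}

\begin{proof}
Integration by parts gives $(-\Delta-\beta)m+\alpha\mu_\eps\avg{\sinh\alpha\vp}=g$, and the last expectation is nonnegative. By \eqref{e:DSS},
\[
\frac{\avg{\sinh\alpha\vp_x}}{\avg{\cosh\alpha\vp_x}}=\tanh\Big(\frac12\int_{-\alpha}^\alpha m_D^{\eta,g+s\delta_x}(x)\,ds\Big)\leq\alpha m(x).
\]
For $S_D$, linearise at $g=0$. For the covariance, differentiate the identity in $g$ and use FKG.
\end{proof}

Call a boundary condition \emph{admissible} if $|\eta|\leq\eps^{-1/2}$.

\begin{proposition}\label{prop:KO}
Let $\eta\geq0$ be admissible and $0\leq g\leq C\eps^{-2}$. If $\Lambda_r(x)\subset D$ and $g\leq H$ on $\Lambda_r(x)$, then $m_D^{\eta,g}(x)\leq A(r,H)$.
\end{proposition}

\begin{proof}
By Griffiths' inequality, $\avg{\sinh\alpha\vp_y}\geq\sinh\alpha m(y)$. At an interior maximum of $m$ we therefore have $\alpha\mu_\eps\sinh\alpha m\leq\beta m+C\eps^{-2}$. Hence $m\leq\eps^{-1/2}$ everywhere.

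For $a_0\leq a\leq\eps^{-1/2}$, let $\ell=\ell(a)$ be the least positive multiple of $\eps$ with $e^{\alpha a}\ell^{2+2b^2}\geq1$. We claim that, if $a_0$ is large,
\begin{equation}\label{e:step}
m_{\Lambda_\ell}^{a,H}(0)\leq a-c_0 .
\end{equation}
Lowering $\mu$ increases the left side, so we replace it by $\mu e^{-\alpha a}\ell^{-2-2b^2}$. Write $\vp=a+\zeta$ and $N=\ell/\eps$, and let $M_\pm$ be the measures on $\Lambda_\ell$ with weights $N^{-2-2b^2}e^{\pm\alpha\zeta_y}$. Relative to the Dirichlet free field, with Green function $G$, the law of $\zeta$ has density proportional to
\[
\exp\Big[-\frac\mu2M_+(\Lambda_\ell)-\frac\mu2e^{-2\alpha a}M_-(\Lambda_\ell)+Y\Big],
\]
where $Y$ is the centred version of $\int(\frac\beta2\zeta^2+(\beta a+H)\zeta)$.

Since $\ell^2a$ is small, $e^Y$ is close to $1$ in $L^2$. It remains bounded in $L^1$ after a shift of $\zeta$ by $-\alpha G(\cdot,y)$. The total masses of $M_\pm$ have bounded means. Because $b^2<1$, the measure $M_+$ converges in law to a nondegenerate multiplicative chaos as $N\to\infty$ \cite{RV}. So $M_+(\Lambda_{\ell/2})\geq c$ with probability at least $c$, for every $N$. It follows that the normalising constant is of order one and that
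\[
\Big\langle\int G(0,\cdot)\,dM_+\Big\rangle\geq c,\qquad\Big\langle\int G(0,\cdot)\,dM_-\Big\rangle\leq C,
\]
the second bound by Girsanov's formula. Also $m\leq2a$ on $\Lambda_\ell$, by \eqref{e:SD}. Integration by parts gives
\[
m(0)=a+\int G(0,\cdot)\big(\beta m+H-\alpha\mu_\eps\avg{\sinh\alpha\vp}\big)\leq a+C\ell^2a-c+Ce^{-2\alpha a},
\]
which proves \eqref{e:step}.

Return to $D$. By \eqref{e:MF} and \eqref{e:step}, if $m\leq a$ within distance $s<r$ of $x$, then $m\leq a-c_0$ within distance $s-\ell(a)$. Start from $a=\eps^{-1/2}$ and iterate until $a\leq a_0$. Since $\ell(a)\leq\eps+e^{-ca}$, the total distance used is at most $C\eps^{1/2}+Ce^{-ca_0}$. This is less than $r/2$ for large $a_0$.
\end{proof}

We fix $A=A(1,1)\geq1$. On a torus, or when $\eta=0$, no condition on the distance to $\partial D$ is needed, here or in the next corollary, because enlarging $D$ increases moments. Let $\mathsf L(y)=1+\log_+(1/(|y|\vee\eps))$.

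\begin{corollary}\label{cor:moments}
Let $\eta$ be admissible and $|g|\leq H$. Let $Q$ be a box of bounded size at distance at least $1$ from $D^c$, let $x\in Q$, and let $|k|\leq\mathsf L(\cdot-x)1_Q$. Then
\[
\avg{e^{\vp(k)}}+\mu_\eps\avg{e^{\pm\alpha\vp_x+\vp(k)}}+\avg{e^{\frac12\mu_\eps\int_Q\cosh\alpha\vp}}\leq C,\qquad\avg{\vp_x^2}\leq\frac1{2\pi}\log\frac1\eps+C .
\]
\end{corollary}

\begin{proof}
By Ginibre's inequality we may assume that all signs are positive. For $k'=\alpha\delta_x+k$,
\[
\log\avg{e^{\vp(k')}}=\int_0^1m_D^{\eta,g+sk'}(k')\,ds .
\]
Let $\ell$ be as in Lemma~\ref{lem:pot}(ii). Proposition~\ref{prop:KO} bounds this magnetisation on $\partial\Lambda_\ell(x)$ and on $Q\setminus\Lambda_\ell(x)$. Inside $\Lambda_\ell(x)$ it is at most $C+\frac{s\alpha}{2\pi}\log(1/(|\cdot-x|\vee\eps))$, by \eqref{e:SD} and that lemma. The integral is thus at most $2b^2\log(1/\eps)+C$. Without the term $\alpha\delta_x$, it is at most $C$.

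The logarithm of the third expectation is an integral of $\mu_\eps\int_Q\avg{\cosh\alpha\vp}$ over measures in which $\mu$ is lowered on $Q$ by a factor at most $2$. It is therefore bounded.

For the last claim, apply Lemma~\ref{lem:pot}(ii) to $\avg{\vp_x;\vp_\cdot}$. Its values on $\partial\Lambda_\ell(x)$ are bounded, by the mean value inequality in each variable and the first estimate.
\end{proof}

Two consequences will be used repeatedly. First, in a fixed bounded domain with $\eta=0$, or on a fixed torus, $\max|\vp|\leq\eps^{-1/2}$ except with probability smaller than any power of $\eps$.

Second, let $\eta=0$, let $g\geq0$ be bounded, and let $0\leq f\leq1$ be supported in a square. Griffiths' inequality $\avg{\vp_x;\vp(f)^2}\geq0$ says that the logarithmic derivative of $\avg{\vp_x;\vp(f)}$ along the fields $g+sf$ is at least $-2\avg{\vp(f)}\geq-C$. Hence
\begin{equation}\label{e:nonsat}
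m_D^{0,g+f}(x)-m_D^{0,g}(x)\geq c\,\avg{\vp_x;\vp(f)}_D^{0,g}.
\end{equation}

\begin{lemma}\label{lem:U}
Let $h\in(0,1]$ and let $N$ be a positive integer. Consider a domain with $\eta=0$, or a large torus, with a field $0\leq g\leq1$ such that $g\leq h$ on $\Lambda_{2N+1}(x)$. Then $\avg{\vp_x}\leq m(h)+C/(hN)+o(1)$ as $\eps\to0$, uniformly in the domain and in $g$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda_N$. Applying \eqref{e:MF} to translates of $\Lambda$ gives $\avg{\vp_x}\leq m_\Lambda^{A,h}(y)$ for every $y\in\Lambda$. By GHS, used twice, and Lemma~\ref{lem:pot}(i),
\[
\int_\Lambda(m_\Lambda^{A,h}-m_\Lambda^{0,h})\leq A\frac{d}{dh}\partial_\Lambda m_\Lambda^{0,h}\leq\frac Ah\partial_\Lambda m_\Lambda^{0,h}\leq\frac{CN}h .
\]
Now average over $y$. The average of $m_\Lambda^{0,h}$ converges to a limit that is at most $m(h)$.
\end{proof}

\subsection{The contact estimate}\label{sec:contact}

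Let $\Omega$ be a rectangle with $\eta=0$, or a torus, made of squares. Let $g_1,g_2$ be constant on squares, with values in $\{0\}\cup[1,H]$. Take independent fields $\vp,\vp'$ with external fields $g_1+g_2$ and $g_1-g_2$, and denote their partition functions by $Z^{++}$ and $Z^{+-}$. Set
\[
u=\frac{\vp+\vp'}{\sqrt2},\qquad v=\frac{\vp-\vp'}{\sqrt2},\qquad
M(x)=2\mu_\eps\cosh\frac{\alpha u_x}{\sqrt2}\cosh\frac{\alpha v_x}{\sqrt2}=\mu_\eps(\cosh\alpha\vp_x+\cosh\alpha\vp'_x).
\]
The fields $u$ and $v$ are ferromagnets with external fields $\sqrt2g_1$ and $\sqrt2g_2$. They interact only through $M$, which depends on $|u|$ and $|v|$.

Give each field its own cluster variables, generating $\sigma$-fields $\cF_u$ and $\cF_v$. Given both, the signs of $u$ and $v$ are independent. Given $\cF_v$, the field $u$ has a law covered by Lemma~\ref{lem:SD}, with $q=\frac{\alpha^2}2\E[M|\cF_v]$, and symmetrically for $v$. We have $Z^{++}\geq Z^{+-}$ and
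\begin{equation}\label{e:overlap}
\frac{d}{d\beta}\log\frac{Z^{++}}{Z^{+-}}=\int_\Omega\E[u^+v^+].
\end{equation}

Let $\cU(B)$ be the event that the square $B$ meets $\cG_u\cup\supp g_1$, define $\cV(B)$ likewise, and put
\[
t(B,B')=\Pb[\cU(B)\cap\cV(B')].
\]
Let $d(B,B')$ be the graph distance between squares. Let $\cB$ be the set of squares at distance at least $30$ from $\Omega^c$, and let $N_\partial$ be the number of other squares in $\Omega$. On a torus, $N_\partial=0$.

\begin{proposition}\label{prop:contact}
For all $R,\delta>0$ there is $C$, independent of $\Omega$, such that as $\eps\to0$ with $\Omega$ fixed,
\[
\sum_{B,B'\in\cB:\ d(B,B')\leq R}t(B,B')\leq C\frac{d}{d\beta}\log\frac{Z^{++}}{Z^{+-}}+\delta N_\partial+o(1).
\]
The error is locally uniform in $\beta$.
\end{proposition}

The proof balances two costs. Extending a cluster through a region where $M$ has mass $s$ costs $e^{-C\sqrt s}$, while such a region has probability $e^{-cs}$. Let $Q(B)$ be the $20$-neighbourhood of $B$.

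\begin{lemma}\label{lem:grow}
Let $u$ be a single field as in Lemma~\ref{lem:SD}, on a domain containing $Q(B)$. Assume that on each square its external field $g$ is zero or at least $1$, and that $q(Q(B))\leq s$ with $s\geq1$. Let $B_1$ be equal or adjacent to $B$. Then, with $p=e^{-C\sqrt s}$,
\[
\Pb[u^+(B_1)\geq p]\geq p\,\Pb[B\text{ meets }\cG\cup\supp g].
\]
\end{lemma}

\begin{proof}
We compare with measures on rectangles in $Q(B)$ that have $\eta=0$, $\beta=0$ and a smaller field. For these measures $\int q\leq s$, by Griffiths' inequality. All moments of $u(B')$ are bounded, by the Brascamp--Lieb inequality and \eqref{e:SD}. The constant in $p$ may increase from line to line.

Suppose first that $g\geq1$ on a square $B'$ within distance $15$ of $B$. Use the rectangle $Q(B)$ with field $1_{B'}$. Lemmas~\ref{lem:SD} and~\ref{lem:pot}(iii) give $\E u^+(B_1)\geq p$. Since $\E u^+(B_1)^2\leq\E u(B_1)^2\leq C$, the Paley--Zygmund inequality proves the claim.

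Otherwise, take a rectangle with zero field and two squares $B',B''$ at distance at least $1$ from its complement. Summing over its clusters, set
\[
X=\sum_{\mathcal C}|u|(\mathcal C\cap B')\,|u|(\mathcal C\cap B'').
\]
This is the conditional mean of $u(B')u(B'')$, so the same lemmas give $\E X\geq p$, and $\E X^2\leq C$. Let $Y$ be the integral of $|u|$ over the points of $B'$ connected to $B''$ in the rectangle. Then $X\leq Y\max_{\mathcal C}|u|(\mathcal C\cap B'')$, and the maximum has bounded second moment. Hence the increasing event $\{Y\geq cp^2\}$ has probability at least $cp^2$.

Place $B$ at the origin. Apply this to $[-10,10]\times[4,7]$ and its three rotations, with $B',B''$ at the two ends. Together these events produce an open circuit around $B\cup B_1$. Apply it also to $\Lambda_{10}$, with $B'=B_1$ and $B''$ outside $\Lambda_7$. If $\cG$ meets $B$, it contains the circuit, and hence the points of $B_1$ connected to $B''$. The FKG inequality completes the proof.
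\end{proof}

\begin{lemma}\label{lem:cond}
Let $\Lambda\subset\Omega$ be a box made of squares, and let $\Lambda'$ be its $1$-neighbourhood. Let $W\geq0$ be a function of $(\vp,\vp')$ on $\Lambda$ whose mean is at most $C$ for all admissible boundary conditions on $\partial\Lambda$, and with $\E W^2\leq\eps^{-C}$. Then, for $B\subset\Lambda$ and any $B'$,
\[
\E[1_{\cU(B)\cap\cV(B')}W]\leq C\sum_{B_1\subset\Lambda'}\Big(t(B_1,B')+\sum_{B_2\subset\Lambda'}t(B_1,B_2)\Big)+o(1).
\]
\end{lemma}

\begin{proof}
Compute the ghost clusters using only the variables outside $\Lambda$. On $\cU(B)$, the resulting set $\cG_u\cup\supp g_1$ meets $\Lambda'$. On $\cV(B')$, the resulting set $\cG_v\cup\supp g_2$ meets $\Lambda'$ or $B'$. Condition on all variables outside $\Lambda$. Boundary conditions that are not admissible contribute $o(1)$, by the Cauchy--Schwarz inequality.
\end{proof}

The lemma also handles a factor $u^+(k)$ with $k\geq0$ supported in $B$. Against a function of the cluster variables, it can be replaced by $u(k)1_{\cU(B)}$ and then bounded by $|u(k)|1_{\cU(B)}$. The same holds for $v^+(k)$, and for both factors together. In each use below, the hypothesis on $W$ follows from Corollary~\ref{cor:moments}.

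\begin{proof}[Proof of Proposition~\ref{prop:contact}]
We omit the $o(1)$ terms and use Lemma~\ref{lem:cond} with $\Lambda$ the $22$-neighbourhood of $B$. Write $Q=Q(B)$ and $T(B)=\sum_{B_1,B_2\subset\Lambda'}t(B_1,B_2)$.

\emph{Step 1: moving one cluster.} Condition on $\cF_v$. If $\E[M(Q)|\cF_v]\leq s$, apply Lemma~\ref{lem:grow}. Otherwise the Jensen and FKG inequalities give
\[
\Pb[\cU(B)|\cF_v]\leq e^{-s/8}\E[1_{\cU(B)}e^{M(Q)/8}|\cF_v].
\]
Multiply by $1_{\cV(B')}$ and use Lemma~\ref{lem:cond}. For $\tilde B$ adjacent to $B$,
\begin{equation}\label{e:move}
t(B,B')\leq e^{C_1\sqrt s}\,t(\tilde B,B')+Ce^{-s/8}\Big(T(B)+\sum_{B_1\subset\Lambda'}t(B_1,B')\Big).
\end{equation}

\emph{Step 2: from contact to overlap.} The argument of Step 1, first for $u$ and then for $v$, gives for any $s_1,s_2\geq1$
\begin{align*}
t(B,B)&\leq e^{C\sqrt{s_1}}\,\E[u^+(B)1_{\cV(B)}]+Ce^{-s_1/8}T(B),\\
\E[u^+(B)1_{\cV(B)}]&\leq e^{C\sqrt{s_2}}\,\E[u^+(B)v^+(B)]+Ce^{-s_2/8}T(B).
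\end{align*}
Let $V=\E[v|\cF_u]$. By Lemmas~\ref{lem:SD} and~\ref{lem:pot}(iv), for $y\in B$,
\[
V(y)\geq c\int_Be^{-X(y,z)}V(z)\,dz,\qquad X(y,z)=C\int_Q\mathsf L(y-w)\mathsf L(z-w)\,\E[M(w)|\cF_u]\,dw.
\]
Griffiths' inequality gives $V(z)\E[M(w)|\cF_u]\leq\E[v_z^+M(w)|\cF_u]$. Set $k_w=\mathsf L(\cdot-w)1_B$. Using $1\leq e^{s_3-X}+X/s_3$, we obtain
\[
\E[u^+(B)v^+(B)]\leq Ce^{s_3}\int_B\E[u^+v^+]+\frac C{s_3}\int_Q\E[u^+(k_w)v^+(k_w)M(w)]\,dw.
\]
The last integral is at most $CT(B)$ by Lemma~\ref{lem:cond}. Choose $s_1,s_2,s_3$ large, in this order. For any $\delta'>0$,
\begin{equation}\label{e:close}
t(B,B)\leq C(\delta')\int_B\E[u^+v^+]+\delta'T(B).
\end{equation}

\emph{Step 3: summation.} Let $\theta=e^{-C_1\sqrt s}/16$ and $\Sigma=\sum_{B,B'\in\cB}\theta^{d(B,B')}t(B,B')$. For $B\neq B'$, use \eqref{e:move} with $\tilde B\in\cB$ one step closer to $B'$. Each pair $(\tilde B,B')$ arises at most four times, so the first terms in \eqref{e:move} contribute at most $\Sigma/4$. For $B=B'$, use \eqref{e:close}.

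The error terms increase $d$ by a bounded amount. In those involving a square outside $\cB$, we bound $t$ by $1$. Therefore
\[
\Sigma\leq\tfrac14\Sigma+C(\delta')\int_\Omega\E[u^+v^+]+C\theta^{-C}(e^{-s/8}+\delta')(\Sigma+N_\partial).
\]
Since $\log(1/\theta)=O(\sqrt s)$, we can choose $s$ and then $\delta'$ so that the last coefficient is at most $\theta^R\min(\delta,1)/4$. The claim follows from \eqref{e:overlap}.
\end{proof}

\subsection{The symmetric phase and sharpness}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
Assume (Sub), and consider a domain with $\eta=0$, or a large torus. Apply \eqref{e:MF} to translates of the set in (Sub). By GHS, the resulting magnetisation is below its linearisation at zero field. Hence
\[
m(x)\leq\tfrac34\max_{|y-x|\leq n+1}m(y)+C\max_{|y-x|\leq n}g(y),
\]
where $C$ depends on $n$ and is finite by \eqref{e:nonsat}. For $g=h$ this gives $m\leq4Ch$, so $m^*=0$ and the susceptibility is bounded. For $g=1_{B_0}$ it gives $m(x)\leq Ce^{-\gamma|x|}$. By \eqref{e:nonsat}, the two-point function decays exponentially. By GHS, so does the covariance for each $h>0$, uniformly in $h$. This proves \eqref{e:decay}.

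To verify (Sub) for small $\beta$, take $D=\Lambda_n$, $f=1_{B_0}$ and $w=S_D(f,\cdot)$. By Lemma~\ref{lem:SD}, $-\Delta w=f+\beta w-k$ with $k\geq0$. If $G$ is the Dirichlet Green function of $D$, then
\[
\partial_Dw=1+\beta\int w-\int k,\qquad w(f)\geq G(f,f)-\|Gf\|_\infty\int k .
\]
Both $G(f,f)$ and $\|Gf\|_\infty$ equal $(2\pi)^{-1}\log n+O(1)$, while $w(f)\leq C$ by Corollary~\ref{cor:moments}. Thus $\int k\geq1/2$ for some fixed $n$. Since $\int w\leq Cn^2$, we get $\partial_Dw\leq3/4$ for small $\beta>0$. Some $x\in B_0$ then satisfies (Sub).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Fix a large $n$. Along a sequence $\eps\to0$, every $D\subset[-n,n)^2$ and $x\in D$ satisfy $\partial_DS_D(x,\cdot)>3/4$ at $\beta_1$, and hence on $[\beta_1,\beta]$. Let $\Omega$ be the torus of side $4n$. Let $g_1$ be the indicator of the complement of $[-n,n)^2$, and let $g_2=1_{B_0}$.

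We first show that, for $x\notin\cG_u$,
\begin{equation}\label{e:outside}
\E[v_x^+|\cG_u]\geq\sqrt2\,m^{0,g_2}_{\Omega\setminus\cG_u}(x).
\end{equation}
The right side is the mean of $v_x$ for two independent fields on $\Omega\setminus\cG_u$ with external fields $\pm g_2$. Under that law, $(-|u|,|v|)$ satisfies the FKG lattice condition: the two Ising partition functions are log-supermodular, and $M(x)$ is a product of increasing functions of $|u_x|$ and $|v_x|$.

Condition on $\cG_u$ and on the values of $|u|,|v|$ there. This multiplies that law by two factors. The closed edges from $\Omega\setminus\cG_u$ to $\cG_u$ and to the ghost give a decreasing function of $|u|$. The additional couplings of $v$ give an increasing function of $|v|$, by Griffiths' inequality, and they also increase the conditional mean of the sign of $v_x$. The FKG inequality now gives \eqref{e:outside}.

Let $D$ be the union of the squares $B$ for which $\cU(B)$ fails, and let $F=\{\dist(B_0,D^c)\geq2\}$. On $F$, Lemma~\ref{lem:pot}(i) and \eqref{e:nonsat} give
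\[
\int_{\{x\in D:\ \dist(x,D^c)<1\}}m_D^{0,g_2}\geq c\,\partial_Dm_D^{0,g_2}\geq c\,\partial_DS_D(g_2,\cdot)\geq c .
\]
By \eqref{e:outside} and Griffiths' inequality, $c\,\Pb[F]\leq\sum\E[1_{\cU(B)}v^+(B')]$, where the sum is over squares that touch. Also $\Pb[F^c]\leq\sum_{d(B,B_0)\leq6}t(B,B_0)$, because $\cV(B_0)$ always holds. Lemma~\ref{lem:cond} therefore gives, for a fixed $R$,
\[
\sum_{d(B,B')\leq R}t(B,B')\geq c-o(1).
\]

Integrate Proposition~\ref{prop:contact} over $[\beta_1,\beta]$ and use \eqref{e:DSS}:
\[
c(\beta-\beta_1)-o(1)\leq\log\frac{Z^{++}}{Z^{+-}}=\int_{-1}^1m_\Omega^{g_1+sg_2}(B_0)\,ds\leq2m_\Omega^{g_1}(B_0).
\]
By Lemma~\ref{lem:U}, the right side is at most $2m(h)+C/(hn)+o(1)$. Let $\eps\to0$, then $n\to\infty$, then $h\to0$.
\end{proof}

\subsection{Surface tension and open circuits}\label{sec:tension}

As in \cite{Bod,Sev}, we prove that an interface is costly and then remove the boundary condition at a smaller cost. The GHS inequality allows us to work with a single straight wall, for which the removal is elementary. A \emph{dual path} is a path of faces that crosses only closed edges. Edges outside the domain are closed.

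\begin{lemma}\label{lem:dual}
In a fixed bounded domain with $\eta=0$, let $g\geq0$ be bounded and vanish on $\Lambda_{16}(z)$. For small $\eps$, a dual circuit in $\Lambda_{16}(z)$ surrounds $\Lambda_{10}(z)$ with probability at least $c$, where $c$ does not depend on the domain.
\end{lemma}

\begin{proof}
Condition on the cluster variables outside the annulus $\{10<|x-z|<15\}$. By domination, it suffices to treat this annulus with boundary condition $\eps^{-1/2}$. Its two boundaries are disconnected with probability $e^{-\mathcal H}$, where $e^{\mathcal H}$ is the ratio of the partition functions with equal and with opposite signs on them.

Regard the sign of the outer boundary as an Ising spin, whose mean is $\tanh(\mathcal H/2)$. By Theorem~\ref{thm:MF} and Proposition~\ref{prop:KO}, $\mathcal H$ increases if we move the inner boundary to radius $11$ and give it the value $A$. After this change, integrate over the inner value from $-A$ to $A$. By \eqref{e:DSS}, $\mathcal H$ is at most $2A$ times the inner part of $\partial_Dm$, where $m$ is the magnetisation with inner value $0$. This is bounded, by Lemma~\ref{lem:pot}(i) and by Proposition~\ref{prop:KO} applied with the hole filled in.
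\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:circuits}]
Let $m_1=m^*(\beta_1)>0$. For a large integer $n$, set
\[
\Omega_n=[-n,n)\times[-100,n),\qquad W_+=[20,n-30)\times[0,1),\qquad W_-=[30-n,-20)\times[0,1).
\]
Take $\Omega=\Omega_n$, $g_1=H1_{W_+}$ and $g_2=H1_{W_-}$, with $H$ chosen below. Let $m,m'$ be the means of $\vp,\vp'$. The next three steps hold for $\eps$ small depending on $n$.

\emph{Step 1: one wall magnetises.} Let $Q=\Lambda_r(z)$ with $2\leq r\leq n$. By \eqref{e:MF} and translation, $m_Q^{A,h}(z)\geq m_D^{0,h}(B_0)$ for every $D$ and $h\in(0,1]$. So $m_Q^{A,h}(z)\geq3m_1/4$ for small $\eps$. Removing $h$ costs at most $Cn^2h$, by GHS and \eqref{e:nonsat}. Taking $h$ small gives $m_Q^{A,0}(z)\geq m_1/2$.

Let $Q^\partial$ be the layer of $Q$ at distance less than $1$ from $Q^c$. By Lemma~\ref{lem:pot}(i) for $\avg{\vp_z;\vp_\cdot}$, the magnetisation at $z$ with boundary condition $(1-s)A$ and field $sH1_{Q^\partial}$ increases in $s\in[0,1]$, provided that $H=CA$ with $C$ large. The layer is covered by eight half-sides related by symmetries of $Q$. By GHS, the magnetisation is subadditive in the field. Thus the field $H$ on one half-side produces at least $m_1/16$ at $z$.

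Choose $Q$ with its base on the horizontal axis. Griffiths' inequality gives, throughout $[\beta_1,\beta]$,
\begin{equation}\label{e:mlower}
m(z)\geq m_1/16\qquad\text{if }z_1\notin[-20,20),\quad|z_1|\leq n/3,\quad2\leq z_2\leq n/3 .
\end{equation}

\emph{Step 2: surface tension.} Let $\rho=m'/m$. Independence of $\vp$ and $\vp'$ gives
\[
m(y)m(z)|\rho(y)-\rho(z)|=|\E[u_yv_z-v_yu_z]|\leq\E[u_y^+v_z^++u_z^+v_y^+].
\]
Also $m(1-\rho)=\sqrt2\,\E v^+$ and $m(1+\rho)=\sqrt2\,\E u^+$.

For $20\leq j\leq n/4$, consider the chain of squares with corners $(j,2),\dots,(j,j),(j-1,j),\dots,(20,j)$, followed by its mirror image in reverse order. These chains are disjoint and lie in the region \eqref{e:mlower}. Consecutive squares are at bounded distance. Along a chain $B_1,\dots,B_k$,
\[
2\leq\int_{B_1}(1-\rho)+\sum_i\int_{B_i}\int_{B_{i+1}}|\rho(y)-\rho(z)|+\int_{B_k}(1+\rho).
\]
By Lemma~\ref{lem:cond}, each term is bounded by $C$ times a sum of $t$ over nearby pairs of squares, up to $o(1)$. For the end terms we use that $\cU$ always holds on $W_+$ and $\cV$ on $W_-$.

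The left side in Proposition~\ref{prop:contact} is therefore at least $cn$, for a fixed $R$. Since $N_\partial\leq Cn$, choosing $\delta$ small and integrating over $[\beta_1,\beta]$ gives
\begin{equation}\label{e:tension}
Z^{+-}/Z^{++}\leq e^{-\tau n},
\end{equation}
with $\tau>0$ independent of $n$.

\emph{Step 3: removing the wall.} Let $w\leq n/2$ be a large integer. Let $E$ be the event that a dual path joins $[0,1)\times[w+1,w+2)$ to the top or the lateral sides of $\Omega$, crossing only edges at height at least $w$. Write $\Pb^+$ and $\Pb^0$ for the laws in $\Omega$ with fields $g_1+g_2$ and $0$.

The circuits of Lemma~\ref{lem:dual} around the points $(0,10j)$, from below $\Omega$ up to height $w+2$, form a connected chain. Together with $E$, they separate $W_+$ from $W_-$. Such a separation has $\Pb^+$-probability at most $Z^{+-}/Z^{++}$. By FKG and \eqref{e:tension},
\[
\Pb^+[E]\leq e^{-\tau n+Cw}.
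\]

Let $W=W_+\cup W_-$ and $\mathcal R_D=\avg{e^{H\vp(W)}}_D^{0,0}$. On $|\vp|$ and the lattice edges, $\Pb^+$ has density $\prod_{\mathcal C}\cosh(H|\vp|(\mathcal C\cap W))/\mathcal R_\Omega$ with respect to $\Pb^0$. The product is increasing. Conditioning on the variables outside the strip $\Omega'=\Omega\cap\{x_2<w\}$ gives
\[
\Pb^+[E]\geq\Pb^0[E]\,\mathcal R_{\Omega'}/\mathcal R_\Omega .
\]

Let $g_0$ be the indicator of $\R\times[0,1)$, and set $e(k)=\int_0^Hm_{\Omega_k}^{0,sg_0}(B_0)\,ds$. This sequence is nonnegative, increasing, and bounded by a constant $C_2$. Write $\log\mathcal R_D$ as the integral over the field strength of the magnetisation on $W$. Each square of $W$ contributes at most $e(2n)$ in $\Omega$. All but $Cw$ of them contribute at least $e(w)$ in $\Omega'$. Hence
\[
\Pb^0[E]\leq\exp\big[-\tau n+C_3w+2n(e(2n)-e(w))\big].
\]

Take $n=Jw$ with a fixed integer $J\geq\max(2,4C_3/\tau)$, and consider the scales $w_i=(2J)^iw_0$. For some $i\leq8C_2/\tau$ we have $e(w_{i+1})-e(w_i)\leq\tau/8$. At that scale, $\Pb^0[E]\leq e^{-\tau n/2}$. The scale may depend on $\eps$, but it lies in a fixed finite set.

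Let $L=6n$. If there is no open circuit as in (Sup), a dual path crosses the annulus. Starting it at its lowest face shows that one of $Cn^2$ translates of $E$ occurs, in a translate of $\Omega$ contained in $\Lambda_{2L}$. This has probability at most $Cn^2e^{-\tau n/2}$, which proves (Sup) if $w_0$ is large.

\emph{Step 4: small $\mu$.} Take $L=1$, and let $\lambda$ be the lowest Dirichlet eigenvalue of $-\Delta$ on $\Lambda_2$. For $\mu=0$ and $\beta<\lambda$, the field divided by the ground state is the free field of a transient network. By Lupu's theorem \cite{Lupu}, its open edges can be coupled to contain a Poisson soup of random walk loops in $\Lambda_2$. The intensity is half the loop measure, weighted by $e^{\beta T}$, where $T$ is the duration.

The loops that make a circuit in the annulus during their first unit of time have mass at least $c\int_3^\infty e^{-(\lambda-\beta)T}dT/T$, uniformly in $\eps$. So if $\beta$ is fixed close enough to the continuum eigenvalue, the circuit exists with probability at least $1-\eta_*/4$. At this $\beta$, the $\cosh$ interaction has mean $O(\mu)$, so (Sup) holds for small $\mu>0$.
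\end{proof}

\subsection{Contraction in the ordered phase}\label{sec:contraction}

Assume (Sup). For $\kappa\in(0,1)$, call an edge \emph{good} if it is open and $|\vp|\geq\kappa$ at both ends. A \emph{bad path} is a path of faces that crosses no good edge.

\begin{lemma}\label{lem:peierls}
There are $\kappa,\gamma>0$ such that the following holds for small $\eps$, any $D$ and any $g\geq0$. If a square is at distance at least $r$ from $D^c$, a bad path joins it to distance $r-1$ with probability at most $Ce^{-\gamma r}$.
\end{lemma}

\begin{proof}
Work first in $\Lambda_{2L}$ with zero field. Take independent standard exponential variables $\xi_{xy}$, and open $xy$ when $2\vp_x\vp_y>\xi_{xy}$. Let $E_s$ be the event that the annulus contains a circuit on which $\vp>s$ and $2(\vp_x-s)(\vp_y-s)>\xi_{xy}$. Then $E_\kappa\subset E_0$.

Let $\chi$ be a smooth cutoff equal to $1$ on the annulus. The difference $\Pb[E_0]-\Pb[E_\kappa]$ is at most the total variation distance between $\vp$ and $\vp-\kappa\chi$. By symmetry, the corresponding relative entropy is at most
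\[
\frac{\kappa^2}2\sum_{xy}(\chi_x-\chi_y)^2+\int\mu_\eps\avg{\cosh\alpha\vp}(\cosh\alpha\kappa\chi-1)\leq C\kappa^2 .
\]
The same applies to $-\vp$. By Pinsker's inequality, for small $\kappa$ a good circuit exists with probability at least $1-\eta_*$.

A bad path as in the statement passes along a $*$-connected path of $k\geq r/L-10$ points of $L\Z^2$ whose boxes lie in $D$ and whose annuli contain no good circuit. At least $k/25$ of these boxes are disjoint. By conditional domination, the probability is at most $C(8\eta_*^{1/25})^k=C2^{-k}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sup}]
We first show that $m^*>0$. Take $D=\Lambda_N$, with field $1$ outside $[-n,n)^2$. By Lemma~\ref{lem:peierls} and duality, for a fixed $r$ a path of good edges joins $\Lambda_r$ to distance $N/2$ with probability at least $1/2$. As $N\to\infty$ at fixed $\eps$, it is joined to the ghost with probability tending to one. Lemma~\ref{lem:grow} and Corollary~\ref{cor:moments} give $m(B)\geq c$ for some square $B$ meeting $\Lambda_r$, uniformly in $n$. Lemma~\ref{lem:U} then gives $m^*\geq c$.

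For the decay, fix $h\in(0,1/2]$ and $x\in B_0$. Let $f=\frac121_B$, where $B\subset\{y_2\geq n\}$ is a square and $n$ is large. Set
\[
\bar m=\sup_Dm_D^{0,h+f}(x),\qquad\delta(D)=\bar m-m_D^{0,h}(x)\in[0,A].
\]
Let $I$ be the $2$-neighbourhood of the vertical segment of length $N$ below $x$. We let $N\to\infty$ at fixed $\eps$, and write $o_N(1)$ for the corresponding errors. We consider finite domains $D\subset\{y_2<n\}$ that contain $I$, and for which the closed faces with a corner outside $D$ have connected union.

\emph{One step.} Sample $\nu_D^{0,h}$. Let $\mathcal K$ be the union of the closed faces joined by a bad path to a face with a corner outside $D$. Let $F=\{\mathcal K\cap I=\emptyset\}$. On $F$, let $O$ be the component of $\R^2\setminus\mathcal K$ containing $I$, and let $D'$ be its set of lattice points.

Since $\mathcal K$ is connected, $O$ is simply connected and $D'$ is again a domain of the kind considered. The boundary of $O$ is a connected union of good edges and contains $\partial D'$. It has at least $N/\eps$ vertices, so $\vp$ is negative on it with probability at most $2e^{-2h\kappa\eps N}$. The value of $\mathcal K$ is determined by the variables in $\mathcal K$, so the Markov property applies in $D'$.

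We have $\E[\vp_x1_{F^c}]=\E[\vp_x^+1_{F^c}]\geq0$. Using Cauchy--Schwarz for the negative sign and FKG for the positive one,
\[
m_D^{0,h}(x)\geq\E[1_F\,m_{D'}^{\kappa,h}(x)]-o_N(1).
\]
Let $\theta=\kappa/A$. Concavity in the boundary condition and \eqref{e:MF} give
\[
m_{D'}^{\kappa,h}(x)\geq(1-\theta)m_{D'}^{0,h}(x)+\theta m_{D'}^{A,h}(x)\geq(1-\theta)m_{D'}^{0,h}(x)+\theta\bar m .
\]
This is where we need \eqref{e:MF} for domains with arbitrarily rough boundary. We conclude that
\begin{equation}\label{e:contract}
\delta(D)\leq(1-\theta)\E[1_F\delta(D')]+A\,\Pb[F^c]+o_N(1).
\end{equation}

\emph{Iteration.} Let $\Psi(D)=\sum e^{-\gamma\dist(B',I)/2}$, summed over the squares $B'$ meeting $\partial D$. By Lemma~\ref{lem:peierls}, a square $B'$ that meets $D\cup\partial D$ meets $\mathcal K$ with probability at most $Ce^{-\gamma\dist(B',\partial D)}$. Summing over $B'$ gives
\[
\E[1_F\Psi(D')]+\Pb[F^c]\leq C_4\Psi(D),
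\]
with $C_4\geq2$.

Start from $D_0=(-2N,2N)\times(-2N,n)$, for which $\Psi(D_0)\leq Ce^{-\gamma n/4}+o_N(1)$. Iterate \eqref{e:contract} $k$ times, with a new sample each time:
\[
\delta(D_0)\leq A(1-\theta)^k+CkC_4^ke^{-\gamma n/4}+o_N(1).
\]
Taking $k$ to be a small multiple of $n$ gives $\bar m\leq\sup_Dm_D^{0,h}(x)+Ce^{-cn}$, with constants independent of $\eps$ and $h$.

By Lemma~\ref{lem:U}, the supremum is at most $m(h)+o(1)$ as $\eps\to0$. With \eqref{e:nonsat}, for any fixed box $\Lambda$,
\[
m_\Lambda^{0,h}(B_0)+c\,\avg{\vp(B_0);\vp(B)}_\Lambda^{0,h}\leq m(h)+Ce^{-cn}+o(1).
\]
Let $\eps\to0$ and then $\Lambda\uparrow\R^2$. The first term tends to $m(h)$, so $\avg{\vp(B_0);\vp(B)}_{\nu^h}\leq Ce^{-cn}$. Finally let $h\downarrow0$. Since the covariance kernel is nonnegative and Euclidean invariant, \eqref{e:decay} follows.
\end{proof}

\section{A mean-field bound for potentials in the GHS class}\label{sec:MF}

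Let $\Lambda$ be a finite set and $J_{xy}\geq0$. Consider the measure proportional to
\[
\exp\Big[\sum_{xy}J_{xy}\sigma_x\sigma_y+\sum_xg_x\sigma_x\Big]\prod_xe^{-V_x(\sigma_x)}d\sigma_x ,
\]
where each $V_x$ is even, $C^3$ and superquadratic, with $V_x'$ convex on $[0,\infty)$. Ising spins are also allowed, as limits of quartic potentials. Write $m_x(g)$ for the mean of $\sigma_x$, and $m_x^D$ for the mean in the system restricted to $D\subset\Lambda$.

The DSS inequality, \cite[Theorem~1.1]{DSS} for Ising spins and the main theorem of \cite{ABBD2} for this class, states that $m_x(k+g)-m_x(k-g)\leq m_x(g)-m_x(-g)$ for $g\geq0$ and arbitrary $k$. Since $m_x$ is odd, this reads
\begin{equation}\label{e:DSS2}
m_x(g+k)+m_x(g-k)\leq2m_x(g),
\end{equation}
which is \eqref{e:DSS}. The next theorem implies \eqref{e:MF}. Bounds of this type for a single site or a homogeneous system are classical \cite{Tho,Pea,TH}.

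\begin{theorem}\label{thm:MF}
The function $m_x$ is concave on $[0,\infty)^\Lambda$. For $g\geq0$ and $x\in D\subset\Lambda$,
\[
m_x(g)\leq m_x^D\Big(g+\sum_{y\notin D}J_{\cdot y}\,m_y(g)\Big).
\]
\end{theorem}

\begin{proof}
Inequality \eqref{e:DSS2} gives midpoint concavity on the orthant, and hence concavity.

Let $\Phi(\eta)=m_x^D(g+\sum_{y\notin D}J_{\cdot y}\eta_y)$, so that $m_x(g)=\E\,\Phi(\sigma)$. In the random cluster representation of the whole system, write $\sigma=\sigma^++\xi$, where $\sigma^+\geq0$ is the restriction to the ghost cluster. Given the cluster variables, $\sigma^+$ is fixed and $\xi$ has the same law as $-\xi$. Apply \eqref{e:DSS2} in $D$, and then Jensen's inequality:
\[
\E\,\Phi(\sigma)=\tfrac12\E\big[\Phi(\sigma^++\xi)+\Phi(\sigma^+-\xi)\big]\leq\E\,\Phi(\sigma^+)\leq\Phi(\E\sigma^+).
\]
Since $\E\sigma_y^+=m_y(g)$, this is the claim.
\end{proof}

\appendix
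\section{Estimates for the lattice Laplacian}

\begin{lemma}\label{lem:pot}
Let $w,g,q\geq0$.
\begin{enumerate}
\item[(i)] If $w$ vanishes outside $D$ and $(-\Delta-\beta)w\leq g$ on $D$, then $\partial_Dw\leq C\int(w+g)$, where the integral is over the points of $D$ at distance less than $1$ from $D^c$. For an annulus of width at least $3$, the same holds for the inner boundary alone, whatever the values on the outer one.
\item[(ii)] There is $\ell\in(0,1/4]$ with the following property. If $(-\Delta-\beta)w\leq g$ on $\Lambda_\ell(x)$, then $w\leq C\max_{\partial\Lambda_\ell(x)}w+\Gamma g$ there, where $0\leq\Gamma(y,z)\leq\frac1{2\pi}\log(1/(|y-z|\vee\eps))+C$. If $(-\Delta-\beta)w\leq0$ on $\Lambda_{\ell/4}(x)$, then $w(x)\leq C\int_{\Lambda_{\ell/4}(x)}w$.
\item[(iii)] Let $R$ be a rectangle of bounded size, and let $B,B'$ be squares at distance at least $1$ from $R^c$. If $(-\Delta+q)w\geq1_B$ on $R$, then $w(B')\geq\exp(-C\sqrt{1+q(R)})$.
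\item[(iv)] If $(-\Delta+q)w\geq0$ on the $2$-neighbourhood $R$ of a square $B$, then for $y\in B$,
\[
w(y)\geq c\int_B\exp\Big[-C\int_R\mathsf L(y-x)\mathsf L(z-x)q(x)\,dx\Big]w(z)\,dz .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $\chi\in[0,1]$ equal to $1$ on the relevant part of $D^c$ and vanishing at distance $1/2$ from it, with $|\Delta\chi|\leq C$. Summation by parts expresses the boundary sum as $\int_D(w\Delta\chi-\chi\Delta w)$.

Part (ii) consists of the standard Green function and Poisson kernel bounds in a box with $\beta\ell^2$ small. For the mean value inequality, average the Poisson representation over the size of the box.

Part (iii) is Moser's logarithmic estimate. Note that $w>0$ on $R$. Let $\psi=\min(1,\dist(\cdot,R^c))$ and multiply the inequality by $\psi^2/w$. On an edge $xy$ inside $R$, with $r=w_y/w_x$,
\[
(w_y-w_x)\Big(\frac{\psi_y^2}{w_y}-\frac{\psi_x^2}{w_x}\Big)=(\psi_y-\psi_x)^2-(\psi_x\sqrt r-\psi_y/\sqrt r)^2 .
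\]
An edge leaving $R$ contributes at most $(\psi_y-\psi_x)^2$. Since $|\sqrt r-1/\sqrt r|\geq|\log r|$,
\[
\int_B\frac1w+\sum_{xy:\ \psi_x=\psi_y=1}(\log w_x-\log w_y)^2\leq C+q(R).
\]
Jensen's inequality gives $\int_B\log w\geq-\log(C+q(R))$. The Poincar\'e inequality then gives $\int_{B'}\log w\geq-C\sqrt{1+q(R)}$, and Jensen's inequality once more proves the claim.

For (iv), let $\Gamma^q$ be the Dirichlet Green function of $-\Delta+1+q$ on $R$. The maximum principle gives $w\geq\Gamma^qw$. Jensen's inequality in the Feynman--Kac formula gives
\[
\Gamma^q(y,z)\geq\Gamma^0(y,z)\exp\big[-(\Gamma^0q\Gamma^0)(y,z)/\Gamma^0(y,z)\big].
\]
Finally, $\Gamma^0(y,z)\leq C\mathsf L(y-z)$ on $R$, and $\Gamma^0\geq c$ on $B\times B$.
\end{proof}

\section{Continuum and infinite-volume limits}\label{app:limit}

Let $D\subset\R^2$ be bounded and convex. The lattice Dirichlet free field on $D$, the integral of its Wick square, and $\mu_\eps\int\cosh\alpha\vp$ converge jointly in law. For $b^2<1$ the last limit is a sum of two subcritical multiplicative chaos masses \cite{RV}.

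The weight
\[
\exp\Big[-\mu_\eps\int\cosh\alpha\vp+\frac\beta2\int{:}\vp^2{:}+h\int\vp\Big]
\]
is bounded in $L^2$, uniformly in $\eps$. Indeed, its square has the same form, with mean at most $1$ when $\beta=h=0$. For $\beta,h\geq0$, the logarithmic derivatives of that mean in $\beta$ and $h$ are bounded above by Corollary~\ref{cor:moments}. For $\beta<0$ the Gaussian bound suffices. Hence $\nu_D^{0,h}$ converges as $\eps\to0$, with all its moments. The limit is covariant under Euclidean motions.

By Griffiths' inequality, the moments increase with $D$ and with $h\geq0$. Proposition~\ref{prop:KO} gives $\avg{e^{\vp(f)}}\leq e^{C\|f\|_1}$ for $\|f\|_\infty\leq1$, uniformly in $D$ and in bounded $h$. So $\nu^h$ and $\nu^+$ exist and do not depend on the exhaustion. The monotonicity argument of \cite[Chapter~VIII]{Simon}, applied to this interaction in \cite[Appendix~C]{ABBD}, shows that they are Euclidean invariant, regular and reflection positive. They also satisfy the FKG inequality. For such a measure, \eqref{e:decay} implies clustering and a gap in the Hamiltonian above a unique vacuum \cite[Theorems~VIII.36 and VIII.37]{Simon}.

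A dilation by $s$ maps $(\beta,\mu,h)$ to $(s^2\beta,s^{2+2b^2}\mu,s^2h)$, by the scale covariance of the free field and the chaos. This gives the dependence of $\beta_c$ on $\mu$.

\end{document}
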